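\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\arec}{\alpha_{\mathrm{rec}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\epsilon}

\title{Random $k$-SAT Can Be Solved Beyond the Clustering Threshold\\ for Every $k\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Survey propagation and local search are observed to solve random $k$-SAT formulas at densities where the solutions are believed to have split into clusters, and the solutions they return have trivial cores. We prove that efficient algorithms pass the clustering threshold for every $k\ge3$. Let $\arec(k)$ denote this threshold, defined by reconstruction on the Poisson tree. We show that there are a constant $\delta_k>0$ and a randomized polynomial-time algorithm that, at every density up to $\arec(k)+\delta_k$, finds with high probability a satisfying assignment whose core is trivial. In particular, $\arec(k)$ lies strictly below the satisfiability threshold. The main step concerns the peeling procedure of Maneva, Mossel and Wainwright: in the absence of reconstruction, peeling removes all but a small fraction of the variables in a number of rounds that stays bounded as the density approaches $\arec(k)$. We combine this with a local algorithm that imitates a typical solution below the threshold, and with a procedure that turns any quickly peeled near-solution into an exact solution.
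\end{abstract}

\section{Introduction}

Random $k$-SAT is a standard test of the idea that the difficulty of a search problem can be read from the geometry of its solutions. A formula is drawn by choosing $\alpha n$ random clauses of width $k$ on $n$ variables. Statistical physics predicts that, as the density $\alpha$ grows, the bulk of the solutions first forms one well-connected set, then breaks into many distant clusters, and finally disappears~\cite{MPZ02,KMRSZ07}. Clustering was at first expected to stop local methods. For small $k$, however, both survey propagation and local search continue to work well inside the clustered phase.

Maneva, Mossel and Wainwright~\cite{MMW07} examined this phenomenon through partial assignments. Their \emph{peeling} procedure starts from a solution and repeatedly replaces an unconstrained variable by the symbol $*$; what remains is the \emph{core}. In their experiments with large $3$-SAT formulas, the solutions that were found peeled all the way to the all-$*$ assignment. Such observations led to the view that algorithms are obstructed by frozen variables rather than by clusters~\cite{ZK07,KK07}. This view requires two things: clustering must occur before freezing, and an efficient algorithm must be able to use the gap.

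\subsection{Our contributions}

We prove that, for every $k\ge3$, a polynomial-time algorithm finds solutions on an interval of densities that extends strictly beyond the clustering threshold $\arec(k)$ (Theorem~\ref{thm:main}). As in the experiments of~\cite{MMW07}, these solutions have trivial cores.

The proof has three parts. First, at any density without reconstruction, a local algorithm produces a near-solution that looks locally like a typical solution. Second, such an assignment is peeled almost completely in $L$ rounds, where \emph{$L$ does not grow as the density approaches $\arec(k)$}. Third, if an assignment is peeled almost completely in $L$ rounds, then any $\eps(L)n$ further clauses can be accommodated. Because $L$ is uniform, we can stop very close to the threshold and then add enough clauses to cross it.

The second part is the main one. If peeling is slow, then the chains along which it advances form a branching process that is at most critical. We compare these chains with the ones along which information about a distant boundary is lost. A reflection symmetry and the Cauchy--Schwarz inequality show that the latter are strictly subcritical. Information therefore persists, and reconstruction is possible.

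The result is qualitative. We give no value for $\delta_k$, and the local algorithm uses a finite table whose existence we prove without computing it. The numerical values of $\arec(k)$ quoted below come from the physics literature and are not certified here.

\subsection{Organization}

The paper is arranged as follows.
\begin{itemize}
\item Section~\ref{sec:back} defines peeling and reconstruction, and states the main theorem.
\item Section~\ref{sec:local} constructs the local algorithm.
\item Section~\ref{sec:peel} proves the uniform bound on the peeling time. A moment bound used there is proved in Appendix~\ref{app:moment}.
\item Section~\ref{sec:repair} gives the repair procedure and completes the proof.
\item Section~\ref{sec:concl} discusses open questions.
\end{itemize}

\subsection{Previous work on clustering and algorithms}

The cavity method identifies the onset of clustering with the threshold for reconstruction on a random tree~\cite{MM06,KMRSZ07,MRS08}. Numerical evaluation gives approximately $3.86$, $9.38$ and $19.16$ for $k=3,4,5$. (The value $3.92$ quoted in~\cite{MMW07} is a different quantity, the density at which survey propagation acquires a non-trivial fixed point.) For large $k$, shattering was proved in~\cite{AC08}, the presence of cores in~\cite{AR06}, and precise asymptotics for the reconstruction threshold in~\cite{WYYZa}. The satisfiability threshold is now known to exist and to equal the survey propagation prediction~\cite{DSS22,Car26,AV26}.

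For $k=3$, greedy algorithms are proved to work up to density $3.52$~\cite{KKL06,HS03}. For large $k$, Coja-Oghlan's algorithm reaches $(1-o_k(1))2^k\log k/k$~\cite{CO10}, and low-degree algorithms fail at a constant multiple of this density~\cite{BH21}. The results closest to ours are the samplers of Galanis, \v{S}tefankovi\v{c} and Zhang~\cite{GSZ26} and of Wang, Yin, Yu and Zhang~\cite{WYYZb}. They work for sufficiently large $k$, at every density \emph{below} the reconstruction threshold. On the structural side, Sly and Zhang~\cite{SZ16} proved that reconstruction precedes freezing for colorings with many colors, and Semerjian~\cite{Sem08} related freezing to the size of rearrangements by the cavity method.

We borrow several ideas. Inserting constraints one at a time and resampling nearby variables goes back to Efthymiou~\cite{Eft16}, and was combined with non-reconstruction by Galanis and Zhang~\cite{GZ26}. Comparing a soft recursion with an erasure recursion through a square root is the Bhattacharyya method of coding theory~\cite{RU08}. Freeing a small set of variables and finishing with a matching is the last phase of the algorithm in~\cite{CO10}, and our counting of witnesses is in the spirit of Moser and Tardos~\cite{MT10}.

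\section{Background and problem set-up}\label{sec:back}

\subsection{The $k$-SAT problem and peeling}

\paragraph{Basic notation:} Fix $k\ge3$ and write $\kappa=k-1$. The random formula $\Phi$ of density $\alpha$ has $\lfloor\alpha n\rfloor$ independent clauses, each on $k$ distinct uniformly chosen variables with uniform signs. We put $D=k\alpha/2$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $n\to\infty$. The factor graph joins each clause to its variables.

\paragraph{Peeling:} Let $x$ be an assignment, not necessarily satisfying. A variable \emph{owns} a clause if it provides the only true literal of that clause. Let $K_0(\Phi,x)$ be the set of all variables. Let $K_{t+1}(\Phi,x)$ be the set of variables that own a clause whose other variables all lie in $K_t(\Phi,x)$. These sets decrease with $t$. For a solution $x$, their intersection is the set of non-$*$ variables in the core of $x$, in the sense of~\cite{MMW07}. The core is \emph{trivial} if this intersection is empty.

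\subsection{Belief propagation and reconstruction}

\paragraph{The Poisson tree:} The factor graph of $\Phi$ converges locally to the following tree $T$. Each variable $v$ has two independent Poisson$(D)$ families of child clauses, $U_v$ and $S_v$, and each clause has $\kappa$ child variables. We write $j\in c$ when $j$ is a child of $c$, and $T_v$ for the subtree at $v$. Values are coded so that $x_v=0$ makes the literal of $v$ in its parent clause false; at the root $o$ the coding is arbitrary. The clauses in $U_v$ are satisfied by $x_v=0$, and those in $S_v$ by $x_v=1$. The tree is unimodular, so a property that holds almost surely at the root holds almost surely at every variable~\cite{AL07}.

\begin{definition}
A \emph{fixed point} at density $\alpha$ is a measurable function $p_v=p(T_v)\in(0,1)$ that almost surely satisfies the belief propagation equations
\begin{equation}\label{eq:bp}
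p_v=\frac{A_v}{A_v+B_v},\qquad A_v=\prod_{c\in S_v}(1-\eta_c),\qquad B_v=\prod_{c\in U_v}(1-\eta_c),\qquad \eta_c=\prod_{j\in c}p_j .
\end{equation}
\end{definition}

A fixed point defines a Markov random field $\mu_v$ on the solutions of $T_v$. First, $x_v=0$ with probability $p_v$. Given $x_v$, the child clauses are independent. The subtrees below a child clause $c$ have law $Q_c=\bigotimes_{j\in c}\mu_j$, conditioned on some child having value $1$ if $x_v$ does not satisfy $c$. We write $\mu=\mu_o$. Let $P_v^\ell$ be the conditional $\mu_v$-probability that $x_v=0$, given the values of the variables $\ell$ generations below $v$.

\begin{definition}
A fixed point is \emph{non-reconstructible} if $\E\,\E_\mu|P_o^\ell-p_o|\to0$ as $\ell\to\infty$. The \emph{reconstruction threshold} $\arec(k)$ is the supremum of the densities at which a non-reconstructible fixed point exists.
\end{definition}

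At small densities the tree is finite, so $\arec(k)>0$. The usual choice of $p$ is the limit of belief propagation started from uniform messages. We allow any fixed point, and we take a supremum rather than the first onset of reconstruction. Both choices can only raise the threshold and so strengthen our theorem. For large $k$ there is an equivalent criterion in terms of finite formulas (see~\cite[Section 1.1]{GSZ26}); we work only with the tree.

\paragraph{Peeling on the tree:} Let $K_v^0$ be the event $x_v=0$. Let $K_v^{t+1}$ be the event that $x_v=0$ and that, for some $c\in U_v$, the event $K_j^t$ holds for all $j\in c$. With $f_v^t=\mu_v(K_v^t)$ we have $f^0_v=p_v$ and
\begin{equation}\label{eq:hard}
f_v^{t+1}=p_v\Bigl(1-\prod_{c\in U_v}(1-\varphi_c^t)\Bigr),\qquad \varphi_c^t=\prod_{j\in c}f_j^t .
\end{equation}
Put $F_t=\E f_o^t$. By symmetry, the root survives $t$ rounds of peeling with probability $2F_t$.

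\paragraph{Paths:} A \emph{path} of length $m$ consists of variables $v_0=o,v_1,\dots,v_m$ and clauses $c_i\in U_{v_i}$ with $v_{i+1}\in c_i$. We use the Mecke formula~\cite{LP17} in the following form. The expectation of a sum over paths equals $(D\kappa)^m$ times the expectation of the summand in a tree grown around one given path. In that tree, each of $v_0,\dots,v_{m-1}$ has its usual Poisson families of \emph{side clauses}, each $c_i$ has $\kappa-1$ \emph{side children}, and all attached subtrees, including $T_{v_m}$, are independent. For a positive linear operator $\mathcal L$ on functions of the tree, $\|\mathcal L\|$ denotes the supremum of $\E[\mathcal Lg]/\E g$ over $g\ge0$.

\subsection{Main result}

\begin{theorem}\label{thm:main}
For every $k\ge3$ there are $\delta_k>0$ and a randomized polynomial-time algorithm with the following property. At every fixed density $\alpha\le\arec(k)+\delta_k$, the algorithm w.h.p.\ finds a satisfying assignment of $\Phi$ whose core is trivial. In particular, the satisfiability threshold is at least $\arec(k)+\delta_k$.
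\end{theorem}

\section{A local algorithm in the absence of reconstruction}\label{sec:local}

In this section we imitate $\mu$ by a local rule. The edges of the tree are inserted in rounds. When an edge cannot be inserted correctly, we replace what lies behind it by a simulated branch. The distribution then stays exactly right, so errors made in one round are not amplified in later ones.

\begin{proposition}\label{prop:local}
Suppose that there is a non-reconstructible fixed point at density $\alpha$. For every $L\ge1$ and $\eps>0$, there is a randomized polynomial-time algorithm that w.h.p.\ outputs an assignment $x$ violating at most $\eps n$ clauses of $\Phi$ and satisfying $|K_L(\Phi,x)|\le(2F_L+\eps)n$.
\end{proposition}

\subsection{Types and clusters}

We call both variables and clauses \emph{nodes}, and measure distance in the factor graph. The \emph{state} of a variable is its value, and the state of a clause is the tuple of truth values of its literals. Thus each edge has a \emph{bit}, the truth value of its literal, which can be read from the state at either end.

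Applying the fixed point to the two branches on either side of an edge gives its two messages, $p$ and $\eta$. Give each edge an independent uniform \emph{label} in $\{1,\dots,N\}$. The \emph{type} of an edge consists of its sign, its messages and its label. The $\mu$-law of the state of a node is a function of the types of its edges. The probability $\beta\in(0,1)$ that the bit of an edge is $1$ is a function of its type.

The typed tree is a multitype branching process. Indeed, the untyped branches hanging from a finite subtree are independent. The types in the subtree depend on such a branch only through the message it sends, and the types inside the branch depend on the rest only through the message it receives.

An \emph{$s$-cluster} is a connected component of the graph formed by the edges with label at most $s$. The \emph{stage-$s$ law} is the law of the typed tree together with states that are independent on distinct $s$-clusters and have the marginal law of $\mu$ on each. At stage $0$ the states of the nodes are independent. At stage $N$ they have law $\mu$.

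\subsection{One round}

Fix $\ell\ge1$ and an $(s-1)$-cluster $C$. An \emph{end} of $C$ is a node of $C$ together with an incident edge of label $s$. An end is \emph{isolated} if no other end of $C$ lies within distance $4\ell$. The \emph{ball} of an isolated end consists of the nodes of $C$ within distance $2\ell-1$ of it. Other ends have empty balls.

Let $Y(C)$ consist of $C$, the types of all edges incident to it, and the states outside the balls. Given $Y(C)$, the states in different balls are independent. For an end $a$, let $P_a$ be the conditional probability, given $Y(C)$, that its bit is $1$. Under the stage-$(s-1)$ law, $P_a$ has mean $\beta$ given the typed tree. For the two ends $a,b$ of an edge, set
\[
w(P_a,P_b)=\frac{P_aP_b}{\beta}+\frac{(1-P_a)(1-P_b)}{1-\beta}=1+\frac{(P_a-\beta)(P_b-\beta)}{\beta(1-\beta)} .
\]
The average of $w$ over either argument is $1$. Round $s$ acts on a forest of typed trees with states, as follows.
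\begin{enumerate}
\item Keep each edge of label $s$ independently with probability $\min\{1,w(P_a,P_b)\}$, and otherwise \emph{cut} it.
\item If an edge is cut, attach a new branch with states at its end $a$. Draw this branch from the stage-$(s-1)$ law of the branch behind an edge of that type, reweighted by $(w(P_a,P_{b'})-1)^+$, where $b'$ is the end on the new branch. Do the same at $b$. Apply steps 1 and 2 to the other edges of label $s$ in the new branches.
\item For every edge of label $s$ in the resulting forest, resample its two balls. Use the product of their conditional laws, reweighted by $\one[\text{the two bits agree}]$ divided by the $\mu$-probability of the common bit.
\end{enumerate}

\begin{lemma}\label{lem:round}
If the tree containing the root has the stage-$(s-1)$ law before round $s$, then it has the stage-$s$ law afterwards.
\end{lemma}

\begin{proof}
Reveal the data $Y(C)$ one $(s-1)$-cluster at a time, moving away from the root. Under the stage-$(s-1)$ law, the data of the next cluster has a law that depends only on the type and direction of the edge crossed. If that edge has label $s$, steps 1 and 2 multiply this law by the density $\min\{1,w\}+(w-1)^+=w$. Here we use $\E(1-w)^+=\E(w-1)^+$, with $P_a$ held fixed.

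Now consider finitely many $(s-1)$-clusters joined by edges of label $s$. Under $\mu$, the joint law of their states is the product of the laws on the clusters, multiplied by the factor in step 3 for each joining edge. Integrating out the balls turns these factors into $\prod w(P_a,P_b)$. So the data $Y(C)$ have the same joint law after step 2 as under the stage-$s$ law. Step 3 draws the balls from their stage-$s$ conditional law given these data.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Start from stage $0$ and run rounds $1,\dots,N$. Let $e_\ell(v)$ be the $\mu$-mean absolute change in the marginal of $x_v$ caused by revealing all variables at distance at least $2\ell$ from $v$. It decreases in $\ell$, and by non-reconstruction it tends to zero almost surely for every $v$.

Consider an edge whose end $a$ is at a variable $v$. Given the typed tree, $P_a$ and $P_b$ are independent, and $\E|P_b-\beta|\le2\beta(1-\beta)$. So the edge is cut with probability at most $2\E|P_a-\beta|$. If $a$ is isolated, this is at most $2e_\ell(v)$ by Jensen's inequality.

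Fix $r$. Sum this bound over the rounds, using Lemma~\ref{lem:round}. The probability that an edge within distance $r$ of the root is ever cut is at most
\[
2\,\E\sum_{\text{edges within distance }r}\bigl(e_\ell(v)+\one[a\text{ is not isolated}]\bigr).
\]
By dominated convergence, this is as small as we like if we take $\ell$ large and then $N$ large. The final values of the original variables therefore form an assignment of $T$ whose law, jointly with $T$ and within distance $r$ of the root, is arbitrarily close to that given by $\mu$.

The construction does not refer to the root. All its random choices, including those in the new branches, can be read from independent uniform random variables attached to the nodes and edges of $T$. The final value at $v$ is thus an isomorphism-invariant measurable function of $(T,v)$ and these random variables. Up to an event of arbitrarily small probability, it agrees with a rule given by a finite table that reads a bounded neighborhood and finitely many random bits.

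Apply this rule at each variable of $\Phi$, with a default value where the neighborhood is not in the table. The frequencies of bounded neighborhoods in $\Phi$, with independent random bits attached, converge in probability to their probabilities in $T$. Membership in $K_L$ and violation of a clause are local properties, so both bounds follow.
\end{proof}

\section{Peeling up to the reconstruction threshold}\label{sec:peel}

We now show that peeling does not slow down as the density approaches $\arec(k)$.

\begin{theorem}\label{thm:peel}
For all $0<\alpha_0<\alpha_1$ and $\delta>0$ there is an $L$ such that every non-reconstructible fixed point with density in $[\alpha_0,\alpha_1]$ satisfies $F_L\le\delta$.
\end{theorem}

The proof needs a uniform bound that keeps the messages away from $0$ and $1$.

\begin{lemma}\label{lem:moment}
There is an $M=M(k,\alpha_0,\alpha_1)$ such that every such fixed point satisfies $\E(1-p_o)^{-1}\le M$.
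\end{lemma}
\begin{proof}
See Appendix~\ref{app:moment}.
\end{proof}

For the rest of the section, suppose that $F_L>\delta$. We derive a contradiction when $L$ is large. Constants depend only on $k,\alpha_0,\alpha_1,\delta$. The integer $m$ is such a constant, and is fixed in Lemma~\ref{lem:contract}.

\subsection{A slow stretch of peeling}

Put $\Delta_v^s=f_v^s-f_v^{s+1}\ge0$ and $\Delta_s=\E\Delta_o^s$. Keeping only the linear terms in~\eqref{eq:hard} gives
\begin{equation}\label{eq:lin}
\Delta_v^{s+1}\ge\frac{A_v}{A_v+B_v}\sum_{c\in U_v}\sum_{j\in c}\Delta_j^s\prod_{i\in c\setminus j}f_i^{s+1}\prod_{c'\in U_v\setminus c}(1-\varphi_{c'}^s).
\end{equation}
Restricting to trees in which $c$ is the only clause at the root, we get $\Delta_{s+1}\ge c_0\Delta_s$ for $s<L$, with a constant $c_0\in(0,1)$. The root has no clauses with probability $e^{-2D}$, so $\Delta_0\ge e^{-2D}/2$.

Let $s<L$ minimize $\Delta_s$, so that $\Delta_s\le1/L$. If $L$ is large then $s>m$, and $t=s-m$ satisfies
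\begin{equation}\label{eq:slow}
t\ge1,\qquad F_{t+m}>\delta,\qquad 0<\Delta_{t+m}\le\Delta_t,\qquad \tau:=F_t-F_{t+m}\le mc_0^{-m}/L .
\end{equation}
We fix this $t$.

\subsection{Information about the surviving variables}

Let $O_v^\ell=(1-P_v^\ell)/P_v^\ell$, and define
\[
e_v^\ell=\E_{\mu_v}\bigl[\sqrt{O_v^\ell}\,;\,K_v^t\bigr],\qquad a_\ell=\E e_o^\ell .
\]
If $a_\ell$ is small, then generation $\ell$ almost determines the value of a variable that survives $t$ rounds. We have $a_0=0$. Since $\E_{\mu_v}[O_v^\ell;x_v=0]\le1$, the Cauchy--Schwarz inequality gives $e_v^\ell\le1$ and
\begin{equation}\label{eq:shift}
e_v^{\ell+1}\le\sqrt{\Delta_v^t}+\E_{\mu_v}\bigl[\sqrt{O_v^{\ell+1}}\,;\,K_v^{t+1}\bigr].
\end{equation}

For a clause $c$, put $X_c=1-\prod_{j\in c}P_j^\ell$. This is the conditional $Q_c$-probability that a child satisfies $c$, and its mean is $1-\eta_c$. Let $z_c$ be the $Q_c$-expectation of $\sqrt{X_c}$ on the event that $K_j^t$ holds for all $j\in c$. Let $b_c^\ell$ be the expectation on the complementary event. The Cauchy--Schwarz inequality and $\sqrt{X_c}\le\sum_j\sqrt{O_j^\ell}$ give
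\begin{equation}\label{eq:bz}
b_c^\ell+z_c\le\sqrt{1-\eta_c},\qquad b_c^\ell\le\sqrt{(1-\eta_c)(1-\varphi_c^t)},\qquad z_c\le\sum_{j\in c}e_j^\ell\prod_{i\in c\setminus j}f_i^t .
\end{equation}

By Bayes' rule, $O_v^{\ell+1}=\prod_{U_v}X_c/\prod_{S_v}X_c$. On the event $x_v=0$, the measure $\mu_v$ is $(A_v+B_v)^{-1}\bigotimes_cQ_c$, restricted so that each clause of $S_v$ is satisfied by a child. Hence the last term of~\eqref{eq:shift} equals
\[
\frac1{A_v+B_v}\prod_{c\in S_v}(b_c^\ell+z_c)\Bigl[\prod_{c\in U_v}(b_c^\ell+z_c)-\prod_{c\in U_v}b_c^\ell\Bigr].
\]
Expand this in the $z_c$. Since $\sqrt{A_vB_v}\le A_v+B_v$, the terms of degree at least two sum to at most
\[
\sum_{c\ne c'}\frac{z_c}{\sqrt{1-\eta_c}}\,\frac{z_{c'}}{\sqrt{1-\eta_{c'}}} .
\]
Because $\kappa\ge2$, for each $j\in c$ there is another child $i$, and $1-\eta_c\ge1-p_i$. Lemma~\ref{lem:moment} therefore gives $\E[z_c/\sqrt{1-\eta_c}]\le\kappa\sqrt M\,a_\ell$, so these terms have expectation at most $Ca_\ell^2$.

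In the linear terms we use~\eqref{eq:bz} and replace $f_i^t$ by $f_i^{t+m}$. In expectation this costs at most $C\,\E[(f_o^t-f_o^{t+m})(1-p_o)^{-1/2}]\le C\sqrt{M\tau}$. Also $\E\sqrt{\Delta_o^t}\le\sqrt\tau$. We conclude that
\begin{equation}\label{eq:soft}
e^{\ell+1}\le\mathcal L_\ell e^\ell+\mathrm{err}_\ell,\qquad \E\,\mathrm{err}_\ell\le C(a_\ell^2+\sqrt\tau),\qquad\|\mathcal L_\ell\|\le C,
\end{equation}
where $\mathrm{err}_\ell\ge0$ and
\[
(\mathcal L_\ell g)_v=\frac1{A_v+B_v}\sum_{c\in U_v}\sum_{j\in c}g_j\prod_{i\in c\setminus j}f_i^{t+m}\prod_{c'\in (U_v\cup S_v)\setminus c}b_{c'}^\ell .
\]

The middle inequality of~\eqref{eq:bz} is strict for a positive fraction of clauses. Put $\xi=\delta/(8M)$ and $a_*=\delta\sqrt\xi/4$. Call a variable $j$ \emph{$\ell$-good} if $p_j\le1-2\xi$ and $f_j^t-e_j^\ell/\sqrt\xi\ge\delta/4$. Call a clause $\ell$-good if its first child is $\ell$-good and its other children have no child clauses.

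\begin{lemma}\label{lem:good}
There are constants $\gamma\in(0,1)$ and $\nu>0$, not depending on $m$, with the following properties.
\begin{enumerate}
\item[(a)] An $\ell$-good variable has $\Var_{\mu_j}(P_j^\ell)\ge\xi^2\delta/4$.
\item[(b)] An $\ell$-good clause has $\varphi_c^t=0$ and $b_c^\ell\le(1-\gamma)\sqrt{1-\eta_c}$.
\item[(c)] If $a_\ell\le a_*$, then a variable is $\ell$-good with probability at least $\delta/4$, and the expected number of $\ell$-good clauses in $U_v$ is at least $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Markov's inequality, $\mu_j(O_j^\ell\le\xi)\ge f_j^t-e_j^\ell/\sqrt\xi$. On this event $P_j^\ell\ge1-\xi$, while the mean of $P_j^\ell$ is $p_j\le1-2\xi$. This proves (a).

A variable without child clauses has $p=1/2$, and $f^t=0$ since $t\ge1$. So a good clause has $\varphi_c^t=0$ and $\Var(X_c)\ge4^{1-\kappa}\xi^2\delta/4$. The second derivative of the square root is at most $-1/4$ on $(0,1]$, so $\E\sqrt{X_c}\le\sqrt{1-\eta_c}-\Var(X_c)/8$. This proves (b).

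Lemma~\ref{lem:moment} gives $\P(p_o>1-2\xi)\le\delta/4$. If $a_\ell\le a_*$, it follows that $\E[f_o^t-e_o^\ell/\sqrt\xi\,;\,p_o\le1-2\xi]\ge\delta/2$. The integrand is at most $1$, which proves (c).
\end{proof}

\subsection{Comparison along a path}

\begin{lemma}\label{lem:contract}
The constant $m$ can be chosen so that $\|\mathcal L_{\ell+m-1}\cdots\mathcal L_\ell\|\le1/2$ whenever $a_\ell,\dots,a_{\ell+m-1}\le a_*$.
\end{lemma}

\begin{proof}
Grow the tree around a path of length $m$. Let $A_i$ and $B_i$ be the products of $1-\eta_c$ over the side clauses in $S_{v_i}$ and in $U_{v_i}$, respectively. Let $R_i^S$ and $R_i^U$ be the corresponding products of $1-\varphi_c^t$. Let $\pi_i$ and $G_i$ be the products of $p_j$ and of $f_j^{t+m}$ over the side children of $c_i$. Define the partition function
\[
Z=\sum_{x\in\{0,1\}^m}\ \prod_{i<m}A_i^{1-x_i}B_i^{x_i}\prod_{i<m-1}\bigl(1-\pi_i\one[x_i=1,\,x_{i+1}=0]\bigr).
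\]
By~\eqref{eq:bp}, the product $\prod_{i<m}(A_{v_i}+B_{v_i})$ telescopes to the same sum with $B_{m-1}$ multiplied by $1-\pi_{m-1}p_{v_m}$. Hence
\begin{equation}\label{eq:Z}
(1-\pi_{m-1})Z\le\prod_{i<m}(A_{v_i}+B_{v_i})\le Z .
\end{equation}
Put
\[
W=\frac1Z\prod_{i<m}A_iR_i^U\prod_{i<m-1}G_i,\qquad W'=\frac1Z\prod_{i<m}B_iR_i^S\prod_{i<m-1}G_i .
\]
Reverse the order of $v_0,\dots,v_{m-1}$ and exchange $U$ with $S$ at each of them. This preserves the law of the side data. It also preserves $Z$, as one sees by substituting $x_i\mapsto1-x_{m-1-i}$. It exchanges $W$ and $W'$, so $\E W=\E W'$.

Iterate~\eqref{eq:lin} for $s=t,\dots,t+m-1$, using $f^{s+1}\ge f^{t+m}$ and $\varphi^s\le\varphi^t$. With~\eqref{eq:Z} this gives $\Delta_{t+m}\ge\Delta_t\,(D\kappa)^m\,\E G_{m-1}\,\E W$. Since $\E G_{m-1}\ge\delta^{\kappa-1}$, we obtain from~\eqref{eq:slow} that
\begin{equation}\label{eq:critical}
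(D\kappa)^m\,\E W\le\delta^{1-\kappa}.
\end{equation}

Let $J$ be the total number of $(\ell+m-1-i)$-good side clauses in the families $U_{v_i}$, $i<m$. We have $\E[G_{m-1}/(1-\pi_{m-1})]\le M$. By~\eqref{eq:bz}, \eqref{eq:Z} and Lemma~\ref{lem:good}(b),
\[
\|\mathcal L_{\ell+m-1}\cdots\mathcal L_\ell\|\le M(D\kappa)^m\,\E\bigl[(1-\gamma)^J\sqrt{WW'}\bigr]\le M(D\kappa)^m\sqrt{\E[(1-\gamma)^{2J}W]\,\E W'} .
\]
Adding a good clause to $U_{v_i}$ leaves $A_i$ and $R_i^U$ unchanged and decreases $Z$, so it does not decrease $W$. Condition on everything except the good clauses. The Harris inequality for Poisson processes~\cite{LP17} says that an increasing and a decreasing function are negatively correlated. Together with Lemma~\ref{lem:good}(c), it gives
\[
\E[(1-\gamma)^{2J}W]\le\E(1-\gamma)^{2J}\,\E W\le e^{-\gamma\nu m}\,\E W .
\]
By~\eqref{eq:critical}, the norm is at most $M\delta^{1-\kappa}e^{-\gamma\nu m/2}$. This is at most $1/2$ for a large constant $m$.
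\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peel}]
By~\eqref{eq:soft}, $a_{\ell+1}\le C(a_\ell+\sqrt\tau)$. So if $a_\ell+\sqrt\tau$ is below a small constant, then $a_\ell,\dots,a_{\ell+m}\le a_*$. In that case, iterating~\eqref{eq:soft} and applying Lemma~\ref{lem:contract} gives
\[
a_{\ell+m}\le a_\ell/2+C'(a_\ell^2+\sqrt\tau).
\]
Take $L$ large, so that $\tau$ is small. Since $a_0=0$, induction gives $a_\ell\le4C'\sqrt\tau$ for all multiples $\ell$ of $m$, and hence $a_\ell\le a_*$ for all $\ell$. Lemma~\ref{lem:good} now shows that $\E\Var_\mu(P_o^\ell)\ge\xi^2\delta^2/16$ for every $\ell$. This contradicts non-reconstruction.
\end{proof}

\section{Expansion arguments and repair}\label{sec:repair}

In this section we turn a quickly peeled near-solution into a solution. The result holds simultaneously for all assignments, so it does not matter how the near-solution was found.

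\begin{theorem}\label{thm:repair}
For every $\bar\alpha$ there is a $\delta_0>0$ such that, for every $L$, there are $\eps>0$ and a randomized polynomial-time algorithm with the following property. At any density $\alpha\le\bar\alpha$, w.h.p.\ the formula $\Phi$ is such that, whenever $E$ is a set of clauses and $x$ is an assignment with
\[
|E|\le\eps n,\qquad x\text{ satisfies }\Phi\setminus E,\qquad|K_L(\Phi\setminus E,x)|\le\delta_0n,
\]
the algorithm on input $(\Phi,E,x)$ returns a solution of $\Phi$ with trivial core, with probability at least $1-1/n$.
\end{theorem}

\subsection{Sparsity of small sets}

For a set $I$ of variables, let $e(I)=\sum_c(|c\cap I|-1)^+$, where $c\cap I$ is the set of variables of $c$ that lie in $I$. Put $C_0=2+2^k\bar\alpha$.

\begin{lemma}\label{lem:sparse}
For fixed $\gamma\in(0,1]$, w.h.p.\ every $I$ with $|I|\le e^{-C_0/\gamma}n$ satisfies $e(I)\le(1+\gamma)|I|$.
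\end{lemma}

\begin{proof}
If $|I|=s$, then $\E(n/s)^{(|c\cap I|-1)^+}\le1+2^ks/n$ for each clause $c$. By Markov's inequality and a union bound, the failure probability is at most $\sum_s[e^{1+2^k\bar\alpha}(s/n)^\gamma]^s=o(1)$, where the sum is over $1\le s\le e^{-C_0/\gamma}n$.
\end{proof}

Set $\delta_0=e^{-3C_0}/2$. Let $d$ be a large constant, depending on $k,\bar\alpha,L$, and put
\[
\eps=e^{-d}/k,\qquad\ell=\lceil\sqrt d\,\rceil,\qquad\gamma=\frac1{k(\ell+1)},\qquad\zeta=e^{-C_0/\gamma}=e^{-\Theta(\sqrt d)} .
\]
We assume that the conclusion of Lemma~\ref{lem:sparse} holds with parameters $1/3$ and $\gamma$. The degrees are asymptotically Poisson. So we may also assume that at most $e^{-d}n$ variables have degree above $d$, and that the squared degrees sum to $O(n)$. By the Cauchy--Schwarz inequality, the last property implies that
\begin{equation}\label{eq:nbr}
O(\sqrt{n|I|})\text{ variables share a clause with any given set }I .
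\end{equation}

\subsection{The repair procedure}

\paragraph{Pointers:} Write $K_t=K_t(\Phi\setminus E,x)$. Each owned clause $c\notin E$ receives a \emph{pointer} to one of its false variables. Call such a clause \emph{internal} if all its variables lie in $K_L$.

If $c$ is not internal, it points to a false variable that leaves $K_0\supseteq K_1\supseteq\cdots$ earliest. That variable is outside $K_L$, and it leaves strictly earlier than the owner of $c$. Hence any chain of steps from owner to pointer uses at most $L$ non-internal clauses.

Any $r$ internal clauses cover a set $I\subseteq K_L$ with $2r\le e(I)\le\frac43|I|$, so $3r\le2|I|$. By Hall's theorem, we can let each internal clause place three tokens on its variables so that no variable holds more than two tokens. The pointer of an internal clause is the holder of a uniformly chosen one of its tokens that is not held by its owner. These choices are independent.

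\begin{lemma}\label{lem:chain}
Fix a variable $u$ and $j\ge0$. Consider sequences of $j$ internal clauses in which each clause points to the owner of the next and the last points to $u$. The sum, over all such sequences, of the product of the $j$ pointer probabilities is at most $3(2/3)^j$.
\end{lemma}

\begin{proof}
Let $s(v)\le2$ be the number of tokens that $v$ holds from clauses it owns, and let $\omega(v)=3-s(v)\in[1,3]$. A clause with owner $v$ points to $u$ with probability at most the number of its tokens on $u$ divided by $\omega(v)$. Hence
\[
\sum_c\omega(\text{owner of }c)\,\P(c\text{ points to }u)\le2-s(u)\le\tfrac23\,\omega(u).
\]
The claim follows by iterating this inequality.
\end{proof}

\paragraph{Stars:} We build a set $S_*$ of starred variables, each with an \emph{age}. Every clause is \emph{untouched}, \emph{linked} or \emph{open}. Opening a clause stars all its unstarred variables, with age $0$. We begin by opening the clauses of $E$, and then apply the following rules until neither applies.
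\begin{enumerate}
\item[(a)] Open an untouched clause that has at least two stars, or a linked clause that has at least three.
\item[(b)] Suppose that the only star of an untouched clause is its owner, of age $a$. If $a<\ell$, link the clause and star its pointer with age $a+1$. If $a=\ell$, open the clause.
\end{enumerate}
At the end, open clauses have $k$ stars and linked clauses have two. Every untouched clause contains an unstarred true literal. Thus we have a valid partial assignment in the sense of~\cite{MMW07}, and the next lemma extends it to a solution.

\begin{lemma}\label{lem:hall}
If $|S_*|\le\zeta n$, then the open and linked clauses can be matched to distinct starred variables that they contain.
\end{lemma}

\begin{proof}
Otherwise, take a minimal set $\mathcal C$ of these clauses whose stars form a set $I$ with $|I|<|\mathcal C|$. By minimality, each variable of $I$ lies in at least two clauses of $\mathcal C$. Let $r$ be the number of open clauses in $\mathcal C$. Then $e(I)\ge|\mathcal C|+r>|I|+r$, so $r<\gamma|I|$.

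A variable is the pointer of at most one linked clause. So each variable of $I$ lies in an open clause of $\mathcal C$ or owns a linked clause of $\mathcal C$. Following links increases the age, so from any variable of $I$ we reach an open clause of $\mathcal C$ within $\ell$ steps. Each variable is reached in this way from at most $\ell+1$ variables. Hence $|I|\le k(\ell+1)r=r/\gamma$, a contradiction.
\end{proof}

\subsection{The number of stars}

\begin{lemma}\label{lem:stars}
If $d$ is large enough, then for all large $n$ the expectation of $|S_*|$ over the pointers is at most $\zeta n/2$.
\end{lemma}

\begin{proof}
\emph{A set containing the dense spots.} Let $N_0$ consist of the variables in clauses of $E$ and the variables of degree above $d$, so that $|N_0|\le2e^{-d}n$. Let $N$ maximize $e(N)-(1+2\gamma)|N|$ among supersets of $N_0$ of size at most $\zeta n$. This set does not depend on the pointers. Comparing $N$ with $N_0$ and using Lemma~\ref{lem:sparse}, we get $|N|\le3|N_0|/\gamma\le\zeta n/2$. By maximality,
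\begin{equation}\label{eq:contracted}
e(N\cup W)-e(N)\le(1+2\gamma)|W|\qquad\text{whenever }W\cap N=\emptyset\text{ and }|W|\le\zeta n/2 .
\end{equation}

\emph{Witnesses.} Each star outside $N$ was created by one application of a rule to a clause $c$. Under rule (b), its \emph{parent} is the owner of $c$. Under rule (a), its two parents are two earlier stars of $c$ that were not created by $c$. For a star $u\notin N$, the \emph{witness} $W=W(u)$ is the smallest set that contains $u$ and contains every parent outside $N$ of each of its members. Suppose that $T=|W|$ lies in $[\ell,\zeta n/2]$.

Call a member of $W$ a \emph{fork} if it has two parents, at least one of them in $W$. A clause that created $w\ge1$ members of $W$ contributes at least $w$ to the left side of~\eqref{eq:contracted}. It contributes at least $w+1$ if one of them is a fork. So at most $2\gamma T$ clauses create forks, and the number $f$ of forks is at most $2k\gamma T\le2T/\ell$.

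Call a member of $W$ \emph{ordinary} if it was created by linking an internal clause whose owner is in $W$, and \emph{special} otherwise. Search $W$ from $u$ along parents. The search tree has at most $f+1$ leaves, so it splits into at most $f+1$ paths, and at most $f+1$ members have no parent in $W$.

Along a path, a variable created by an opening under rule (b) is followed by $\ell$ variables created by links, unless the path ends first. There are therefore at most $f+1+T/\ell$ such variables. Every other member of age $0$ is a fork or has no parent in $W$. So at most $3f+2+T/\ell$ members have age $0$. They divide the paths into at most $4f+3+T/\ell$ runs of links, and each run has at most $L$ non-internal links. The number of special members is thus at most
\[
(L+2)(4f+3+T/\ell)\le12(L+2)T/\ell .
\]

\emph{Counting witnesses.} Delete the edges of the search tree that lead from special members to their parents. This leaves $j\le\sigma T$ pieces, where $\sigma=25(L+2)/\ell$. Each piece is a chain of internal links, and the $T-j$ clauses used in these links are distinct.

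The pieces are described by a rooted ordered tree on $j$ nodes, by their lengths, by their first variables, and by the chains themselves. There are at most $4^j$ trees and at most $\binom Tj$ choices of lengths. The first piece starts at $u$. Each later piece starts at a variable that shares a clause with the last variable of a specified earlier piece. That variable is outside $N$, so there are at most $kd$ choices. Summing over the chains with Lemma~\ref{lem:chain}, we obtain
\[
\P\bigl(u\in S_*,\ |W(u)|=T\bigr)\le\sum_{j\le\sigma T}\binom Tj(12kd)^j(2/3)^{T-j}\le(2/3)^T(18ekd/\sigma)^{\sigma T}\le(3/4)^T .
\]
The last inequality holds for large $d$, since $\sigma\log(d/\sigma)\to0$.

\emph{Conclusion.} The size of a witness is at most one more than the sum of the sizes of the witnesses of its parents. So if some witness has size above $3\log^2n$, then some witness has size in $[\log^2n,3\log^2n]$. This has probability $o(1/n)$.

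Put $T_0=\lceil d^{2/3}\rceil$. The expected number of stars whose witness has size at least $T_0$ is at most $4(3/4)^{T_0}n+o(1)$. Every other star lies in $N$, or is joined to $N$ by a path of fewer than $T_0$ variables of degree at most $d$. By~\eqref{eq:nbr}, there are $O(\sqrt{n|N|}\,(kd)^{T_0})\le e^{-d/3}n$ such variables. Both bounds are much smaller than $\zeta n=e^{-\Theta(\sqrt d)}n$ when $d$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
By Lemma~\ref{lem:stars}, $|S_*|\le\zeta n$ with probability at least $1/2$. We draw the pointers up to $\lceil\log_2n\rceil$ times, until this happens. We then find the matching of Lemma~\ref{lem:hall} and set each matched variable so that it satisfies its clause. The other variables keep their values. The result $y$ satisfies $\Phi$.

A variable of $K_L(\Phi,y)$ either lies in $K_L(\Phi\setminus E,x)$ or is within $L$ clauses of a star. Since $\zeta\to0$ as $d\to\infty$, applying~\eqref{eq:nbr} $L$ times gives $|K_L(\Phi,y)|\le2\delta_0n$. Let $I\subseteq K_L(\Phi,y)$ be the set of variables in the core of $y$. Each of them owns a clause contained in $I$, so $2|I|\le e(I)\le\frac43|I|$. Hence $I$ is empty.
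\end{proof}

\subsection{Proof of the main theorem}

Suppose that a non-reconstructible fixed point exists at density $\alpha$. Together, Proposition~\ref{prop:local} and Theorems~\ref{thm:peel} and~\ref{thm:repair} show that $\Phi$ is then satisfiable w.h.p. The first moment bound gives $\alpha\le2^k$, so $\arec$ is finite.

Take $\delta_0$ from Theorem~\ref{thm:repair} with $\bar\alpha=\arec+1$. Take $L$ from Theorem~\ref{thm:peel} for the interval $[\arec/2,\arec]$ and $\delta=\delta_0/4$. Take $\eps\le1$ from Theorem~\ref{thm:repair} for this $L$, and put $\delta_k=\eps/4$. Only now choose a density $\alpha'>\max\{\arec/2,\arec-\eps/4\}$ at which a non-reconstructible fixed point exists.

Let $\Phi$ have density $\arec+\delta_k$. Apply Proposition~\ref{prop:local} to its first $\lfloor\alpha'n\rfloor$ clauses, with error parameter $\min\{\eps/4,\delta_0/2\}$, to obtain $x$. Let $E$ consist of those of these clauses that $x$ violates, together with all the remaining clauses of $\Phi$. Then w.h.p.\ $|E|\le\eps n$ and $|K_L(\Phi\setminus E,x)|\le\delta_0n$. Theorem~\ref{thm:repair} now gives a solution with trivial core.

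At a smaller density, we first add independent random clauses to reach $\arec+\delta_k$. Deleting them afterwards can only shrink the core. \qed

\section{Conclusion}\label{sec:concl}

For every $k\ge3$, the onset of reconstruction does not stop efficient search. Typical solutions just below the threshold are peeled quickly, and quick peeling leaves room for a linear number of additional clauses.

Two questions remain. First, how large can $\delta_k$ be? For $k=3$, experiments suggest that algorithms come close to the satisfiability threshold, and our argument gives no numerical bound. Second, does survey propagation itself pass $\arec(k)$ for small $k$? Theorem~\ref{thm:repair} reduces exact solvability at a given density to two local statistics of an algorithm's output: the fraction of violated clauses, and the fraction of variables that survive a fixed number of rounds of peeling. This may help with both questions.

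\appendix

\section{Proof of Lemma~\ref{lem:moment}}\label{app:moment}

We show that if the messages were not uniformly controlled, then the variables with very large biases would form a core. Define the \emph{field} $h_v=\log(p_v/(1-p_v))$ and the \emph{strength} $u_c=-\log(1-\eta_c)$. Then
\begin{equation}\label{eq:fields}
h_v=\sum_{c\in U_v}u_c-\sum_{c\in S_v}u_c,\qquad\min_{j\in c}h_j-\log\kappa\le u_c\le\bigl(\min_{j\in c}h_j\bigr)^++\log2 .
\end{equation}
The law of $h=h_o$ is symmetric. We write $q(y)=\P(h>y)$ and $\bar D=k\alpha_1/2$.

\subsection{Two estimates for arbitrary fixed points}

\begin{lemma}\label{lem:boot}
If $D\le\bar D$, $y_0\ge0$ and $q(y_0)\le1/(16\bar D)$, then $\E e^{|h|}$ is bounded in terms of $\bar D$ and $y_0$.
\end{lemma}

\begin{proof}
Choose $\lambda\in(0,1]$ with $2^\lambda e^{\lambda y_0}\le1+1/(4\bar D)$. For $z\ge1$, the function $\psi(y)=\min\{e^{\lambda y},z\}$ is submultiplicative on $y\ge0$. Put $g(z)=\E\psi(h^+)$. By~\eqref{eq:fields} and $\kappa\ge2$,
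\[
g(z)\le\exp\bigl(D(\E\psi(u_c)-1)\bigr),\qquad\E\psi(u_c)\le2^\lambda\bigl(e^{\lambda y_0}+g(z)q(y_0)\bigr).
\]
So $g(z)\le2$ implies $g(z)\le e^{1/2}$. As $g$ is continuous and $g(1)=1$, we get $\E e^{\lambda h^+}\le2$.

Now $\P(u_c>y+\log2)\le q(y)^2\le4e^{-2\lambda y}$. This bounds $\E e^{3\lambda u_c/2}$, and hence $\E e^{3\lambda h^+/2}$. Repeating the last step a bounded number of times proves the lemma.
\end{proof}

In particular, each individual fixed point has $\E|h|<\infty$. Put
\[
q_1=\frac{\kappa^2-1}{2\kappa^2},\qquad D_1=\kappa q_1^{1-\kappa}.
\]

\begin{lemma}\label{lem:energy}
For $D\le\bar D$ we have $(1-D/D_1)\int_0^\infty q(y)\,dy\le C(k,\bar D)$.
\end{lemma}

\begin{proof}
Let $p_0,\dots,p_\kappa$ be independent copies of $p_o$. Consider $k$ independent literals, the $i$th false with probability $p_i$, conditioned on at least one being true. Let $\omega_i$ be the conditional probability that the $i$th is false. Put $u_i=-\log(1-\prod_{j\ne i}p_j)$ and $\bar u=-\log(1-\prod_jp_j)$, so that $\bar u\le u_i$. The Mecke formula and symmetry give
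\[
\E|h|-1\le\E[h(2p_o-1)]=2D\,\E[u_0(1-2\omega_0)]\le2D\,\E u_0-\frac{4D}k\,\E\Bigl[\bar u\sum_i\omega_i\Bigr].
\]
Given the first true literal, each later one is true with probability at most $e^{-\bar u}$. So $\sum_i\omega_i\ge\kappa-\kappa e^{-\bar u}$, and $\bar u\sum_i\omega_i\ge\kappa\bar u-\kappa$.

As in~\eqref{eq:fields}, $\E u_0\le\int_0^\infty q^\kappa+\log2$ and $\E\bar u\ge\int_0^\infty q^k-\log k$. Also $\E|h|=2\int_0^\infty q$. Therefore
\[
\int_0^\infty q\,\bigl[1-Dq^{\kappa-1}(1-2\kappa q/k)\bigr]\,dy\le C .
\]
The function $q^{\kappa-1}(1-2\kappa q/k)$ has its maximum $1/D_1$ at $q=q_1$.
\end{proof}

\subsection{A sequence with diverging fields}

Suppose that Lemma~\ref{lem:moment} fails along a sequence of non-reconstructible fixed points. In this appendix, $o(1)$ refers to this sequence. Passing to a subsequence, we may assume that the Poisson means converge to some $D>0$ and that the laws of $h$ converge on $[-\infty,\infty]$. Let $q_0$ be the limiting mass at $+\infty$. Lemma~\ref{lem:boot} gives $q_0>0$, and then Lemma~\ref{lem:energy} gives $D\ge D_1$.

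Choose $H\to\infty$ so slowly that $q(H)$ and $q(3H)$ both tend to $q_0$. Then
\begin{equation}\label{eq:gap}
\lim_{y\to\infty}\limsup\P(y<h\le3H)=0 .
\end{equation}
Call a variable \emph{strong} if its field exceeds $H$, and a clause strong if all its children are strong. The expected number of strong clauses in $U_v$ tends to $\lambda=Dq_0^\kappa$.

By~\eqref{eq:fields} and~\eqref{eq:gap}, the total strength of the non-strong clauses at a variable is tight along the sequence. So the probability that $v$ is strong while $U_v$ has no strong clause is $o(1)$. It follows that $q_0\le1-e^{-\lambda}<\lambda$, that is, $Dq_0^{\kappa-1}>1$.

\begin{lemma}\label{lem:q0}
We have $D\kappa q_0^{\kappa-1}(1-2q_0)\le1$. Consequently $q_0\ge q_1$.
\end{lemma}

\begin{proof}
Suppose that the first inequality fails. Fix large constants $R$ and $y_0$. Call a clause \emph{medium} if one child $j$ has field in $(y_0,H]$ and the others have fields above $3H$. Far enough along the sequence, a medium clause satisfies $h_j\le u_c\le H+1$, because $1-\eta_c\le(1+e^{h_j})^{-1}+\kappa e^{-3H}\le e^{-h_j}$.

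Let $\sigma$ be the law of $h$ restricted to the event that $|h|\le R$ and the root has no medium clause. It is symmetric. By~\eqref{eq:gap}, its mass is as close to $1-2q_0$ as we like.

Put $G(y)=\P(y<h\le H)$. Consider roots that have exactly one medium clause, with that clause in $U_o$. For $y\ge y_0+R$, the Mecke formula gives
\[
G(y)\ge D\kappa q_0^{\kappa-1}\int G(y-\xi)\,\sigma(d\xi)-o(1)\ge\rho\,\E G(y-\xi)-o(1).
\]
Here $\rho>1$ is a constant, and $\xi$ is a symmetric random variable with $|\xi|\le R$.

Iterate this $m$ times from $y=y_0+mR$. A sum of independent copies of $\xi$ is non-negative with probability at least $1/2$, and $G$ is decreasing. So $G(y)\ge\rho^mG(y)/2-o(1)$. But $G(y)$ is bounded away from zero: with positive probability $S_o$ is empty and $U_o$ consists of a large fixed number of clauses whose children have no child clauses. Taking $\rho^m>2$ gives a contradiction.

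For the second claim, let $g(q)=D\kappa q^{\kappa-1}(1-2q)$. If $q_0\le(\kappa-1)/(2\kappa)$, then $g(q_0)\ge Dq_0^{\kappa-1}>1$. On $[(\kappa-1)/(2\kappa),q_1]$ the function $g$ is strictly decreasing, and $g(q_1)=D/D_1\ge1$. So $g(q_0)\le1$ forces $q_0\ge q_1$.
\end{proof}

Define
\[
\theta=D\kappa e^{-\lambda}\max_{q\ge0}q^{\kappa-1}e^{-Dq^\kappa}=\kappa\Bigl(\frac{\kappa-1}{\kappa e}\Bigr)^{1-1/\kappa}D^{1/\kappa}e^{-\lambda}.
\]
We have $\lambda\ge Dq_1^\kappa$, and $D^{1/\kappa}e^{-Dq_1^\kappa}$ is decreasing for $D\ge D_1$. Hence
\begin{equation}\label{eq:theta}
\theta\le\kappa^{1+1/\kappa}\Bigl(\frac{2\kappa}{(\kappa+1)e}\Bigr)^{1-1/\kappa}e^{-(\kappa^2-1)/(2\kappa)}<0.94 .
\end{equation}
Indeed, the middle expression equals $0.935\ldots$ for $\kappa=2$. For $\kappa\ge3$ it is at most $3^{1/3}(2/e)^{2/3}\cdot3e^{-4/3}<0.93$.

\subsection{The strong variables form a core}

Put $z_v^t=(1-f_v^t)\one[v\text{ is strong}]$ and $a_t=\E z_o^t$, so that $a_0\le e^{-H}$. By~\eqref{eq:hard},
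\[
1-f_v^{t+1}\le1-p_v+\prod_{c\in U_v}(1-\varphi_c^t),
\]
and a strong clause has $1-\varphi_c^t\le\sum_{j\in c}z_j^t$. We distinguish whether $U_v$ contains no strong clause, one, or several. This gives, uniformly in $t$,
\begin{equation}\label{eq:J}
z^{t+1}\le\mathcal Jz^t+\mathrm{err}_t,\qquad\E\,\mathrm{err}_t\le Ca_t^2+o(1),\qquad\|\mathcal J\|\le C .
\end{equation}
Here $(\mathcal Jg)_v=\sum_{j\in c}g_j$ if $v$ is strong and $c$ is the only strong clause in $U_v$, and $(\mathcal Jg)_v=0$ otherwise.

To bound $\|\mathcal J^m\|$, grow the tree around a path of length $m$. The path contributes only if the following conditions hold: the $v_i$ and the $c_i$ are strong, and for $i<m$ no side clause in $U_{v_i}$ is strong. The last condition has probability $e^{-\lambda m}+o(1)$.

Let $M_i$ be the smallest field among the side children of $c_i,\dots,c_{m-1}$. Let $Z$ be $m\log2+\log\kappa$ plus the total strength of the non-strong side clauses in $U_{v_0},\dots,U_{v_{m-1}}$. For fixed $m$ we have $\P(Z>H)=o(1)$. On a contributing path, applying~\eqref{eq:fields} upwards from $v_m$ gives
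\[
h_{v_i}\le M_i+Z-\log\kappa-\sum_{c\in S_{v_i}}u_c .
\]
If all children of some clause of $S_{v_i}$ had fields at least $M_i$, we would get $h_{v_i}\le Z$. So unless $Z>H$, there is no such clause for any $i$. This condition does not involve $T_{v_m}$ or the side clauses in the families $U_{v_i}$.

Realize the field of each side child as a non-increasing function of a uniform random variable on $(0,1)$. Let $V_i$ be the largest of these uniform variables among the side children of $c_i,\dots,c_{m-1}$. An independent field is at least $M_i$ with conditional probability at least $V_i$. Therefore
\[
\|\mathcal J^m\|\le(D\kappa e^{-\lambda})^m\,\E\prod_{i<m}e^{-DV_i^\kappa}+o(1).
\]
Round each $V_i$ down to a multiple $y_i$ of $1/s$. The sequence $(y_i)$ is monotone, so it has at most $(m+1)^s$ possible values. Each of them has probability at most $\prod_i(y_i+1/s)^{\kappa-1}$. By~\eqref{eq:theta}, a large fixed $s$ gives $\|\mathcal J^m\|\le(m+1)^s(0.95)^m+o(1)$. This is at most $1/2$ for a large fixed $m$.

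Now~\eqref{eq:J} gives $a_{t+1}\le Ca_t+o(1)$ and $a_{t+m}\le a_t/2+C'a_t^2+o(1)$, uniformly in $t$. Since $a_0=o(1)$, induction gives $\sup_ta_t=o(1)$. Far enough along the sequence, the decreasing limit $f_o^\infty=\lim_tf_o^t$ therefore satisfies $\E f_o^\infty\ge q_0/2$.

On the event $K_o^\ell$, the values in generation $\ell$ force $x_o=0$, so $P_o^\ell=1$. Hence, for every $\ell$,
\[
\E\,\E_\mu|P_o^\ell-p_o|\ge\E[f_o^\infty(1-p_o)]>0 .
\]
This contradicts non-reconstruction, and proves Lemma~\ref{lem:moment}. \qed

\begin{thebibliography}{99}

\bibitem{AC08} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{Proceedings of FOCS}, 2008.

\bibitem{AR06} D.~Achlioptas and F.~Ricci-Tersenghi. On the solution-space geometry of random constraint satisfaction problems. In \emph{Proceedings of STOC}, 2006.

\bibitem{AV26} D.~Achlioptas and F.~Vorobyev. The random $k$-SAT threshold. arXiv:2612.21251, 2026.

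\bibitem{AL07} D.~Aldous and R.~Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.}, 12, 2007.

\bibitem{BH21} G.~Bresler and B.~Huang. The algorithmic phase transition of random $k$-SAT for low degree polynomials. In \emph{Proceedings of FOCS}, 2021.

\bibitem{Car26} G.~Carenini. ECCC Report TR26-229, 2026.

\bibitem{CO10} A.~Coja-Oghlan. A better algorithm for random $k$-SAT. \emph{SIAM J. Comput.}, 39, 2010.

\bibitem{DSS22} J.~Ding, A.~Sly, and N.~Sun. Proof of the satisfiability conjecture for large $k$. \emph{Ann. of Math.}, 196, 2022.

\bibitem{Eft16} C.~Efthymiou. A simple algorithm for sampling colorings of $G(n,d/n)$ up to the Gibbs uniqueness threshold. \emph{SIAM J. Comput.}, 45, 2016.

\bibitem{GSZ26} A.~Galanis, D.~\v{S}tefankovi\v{c}, and X.~Zhang. Sampling solutions of random $k$-SAT up to the reconstruction threshold. arXiv:2612.35227, 2026.

\bibitem{GZ26} A.~Galanis and X.~Zhang. Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185, 2026.

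\bibitem{HS03} M.~Hajiaghayi and G.~Sorkin. The satisfiability threshold of random 3-SAT is at least 3.52. arXiv:math/0310193, 2003.

\bibitem{KKL06} A.~Kaporis, L.~Kirousis, and E.~Lalas. The probabilistic analysis of a greedy satisfiability algorithm. \emph{Random Structures Algorithms}, 28, 2006.

\bibitem{KK07} F.~Krzakala and J.~Kurchan. Landscape analysis of constraint satisfaction problems. \emph{Phys. Rev. E}, 76, 2007.

\bibitem{KMRSZ07} F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian, and L.~Zdeborov\'a. Gibbs states and the set of solutions of random constraint satisfaction problems. \emph{Proc. Natl. Acad. Sci. USA}, 104, 2007.

\bibitem{LP17} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{MMW07} E.~Maneva, E.~Mossel, and M.~J. Wainwright. A new look at survey propagation and its generalizations. \emph{J. ACM}, 54, 2007. arXiv:cs/0409012.

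\bibitem{MM06} M.~M\'ezard and A.~Montanari. Reconstruction on trees and spin glass transition. \emph{J. Stat. Phys.}, 124, 2006.

\bibitem{MPZ02} M.~M\'ezard, G.~Parisi, and R.~Zecchina. Analytic and algorithmic solution of random satisfiability problems. \emph{Science}, 297, 2002.

\bibitem{MRS08} A.~Montanari, F.~Ricci-Tersenghi, and G.~Semerjian. Clusters of solutions and replica symmetry breaking in random $k$-satisfiability. \emph{J. Stat. Mech.}, P04004, 2008.

\bibitem{MT10} R.~Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM}, 57, 2010.

\bibitem{RU08} T.~Richardson and R.~Urbanke. \emph{Modern Coding Theory}. Cambridge University Press, 2008.

\bibitem{Sem08} G.~Semerjian. On the freezing of variables in random constraint satisfaction problems. \emph{J. Stat. Phys.}, 130, 2008.

\bibitem{SZ16} A.~Sly and Y.~Zhang. Reconstruction of colourings without freezing. arXiv:1610.02770, 2016.

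\bibitem{WYYZa} C.~Wang, Y.~Yin, Y.~Yu, and Y.~Zhang. Single-variable connectivity in random $k$-SAT. arXiv:2611.05981, 2026.

\bibitem{WYYZb} C.~Wang, Y.~Yin, Y.~Yu, and Y.~Zhang. Single-site Glauber dynamics samples solutions of random $k$-SAT up to reconstruction. arXiv:2612.37672, 2026.

\bibitem{ZK07} L.~Zdeborov\'a and F.~Krzakala. Phase transitions in the coloring of random graphs. \emph{Phys. Rev. E}, 76, 2007.

\end{thebibliography}

\end{document}
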